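\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}

\begin{document}
\title[The Talbot effect and the Mizohata--Takeuchi conjecture]{The Talbot effect\\ and the local Mizohata--Takeuchi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the Talbot effect, the periodic revival of a Schr\"odinger wave issued from a comb, to disprove the local Mizohata--Takeuchi conjecture for the sphere and for the paraboloid. More generally, in every dimension and for every $C^{2,\alpha}$ hypersurface that is not flat, the conjectured weighted extension estimate fails by a power of the radius. Our combs are indexed by the integers of totally real number fields of large degree. We deduce that Stein's weighted inequality is false for the Bochner--Riesz means of small positive order.
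\end{abstract}
\maketitle

\section{Introduction}
In this article we build quasi-periodic solutions of the linear Schr\"odinger equation that concentrate on a weight much more than any free classical particle can. We then turn them into counterexamples, with a power loss, to two conjectures of Fourier restriction theory.

\subsection{Weighted estimates: the conjectures of Mizohata--Takeuchi and of Stein}
Let $n\geq2$ and let $\Sigma\subset\R^n$ be a compact hypersurface, possibly with boundary, with surface measure $\sigma$. We write $e(s)=e^{2\pi is}$. For $g\in L^2(\Sigma)$ and a Borel weight $w\geq 0$ we set
$$Eg(z)=\int_\Sigma g(\zeta)e(z\cdot\zeta)\,d\sigma(\zeta),\qquad \|Xw\|_\infty=\sup_\ell\int_\ell w\,ds,$$
where $\ell$ runs over all the lines of $\R^n$. The Mizohata--Takeuchi conjecture is the inequality
\begin{equation}\label{MT}
\int_{\R^n}|Eg|^2w\leq C\|Xw\|_\infty\|g\|_{L^2(\Sigma)}^2.
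\end{equation}
It comes from the work of Takeuchi \cite{Ta} and Mizohata \cite{Mi} on first order perturbations of the Schr\"odinger equation. If $\Sigma$ lies in a hyperplane, \eqref{MT} follows from Plancherel's theorem. For the sphere and radial weights it was proved by Barcel\'o, Ruiz and Vega \cite{BRV} and by Carbery and Soria \cite{CS}.

In restriction theory one usually allows an arbitrarily small power of the scale. This leads to the \emph{local} conjecture: for all $\varepsilon>0$ and $R\geq1$,
\begin{equation}\label{LMT}
\int_{B_R}|Eg|^2w\leq C_\varepsilon R^\varepsilon\|Xw\|_\infty\|g\|_{L^2(\Sigma)}^2,
\end{equation}
with $B_R$ the ball of radius $R$ centered at the origin. For strictly convex hypersurfaces with non-vanishing curvature, Carbery, Iliopoulou and Wang \cite{CIW} proved \eqref{LMT} for all $\varepsilon>\frac{n-1}{n+1}$.

A companion problem was raised by Stein \cite{St}, who asked whether the Bochner--Riesz operators $S^\lambda$, with multiplier $(1-|\zeta|^2)_+^\lambda$, are controlled in weighted $L^2$ by maximal functions of Kakeya type. Let $\mathcal Mw(z)$ be the supremum of the averages of $w$ over all rectangular boxes containing $z$, of any shape and orientation. A weak form of this control is the inequality
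\begin{equation}\label{Stein}
\int_{\R^n}|S^\lambda f|^2w\leq C_{\lambda,p}\int_{\R^n}|f|^2\big(\mathcal M(w^p)\big)^{1/p},
\end{equation}
for all $\lambda>0$ and $p>1$. We refer to \cite{CRS} for the case of radial weights.

\subsection{The Talbot effect: from one profile to a comb}
Let $a\in C_c^\infty(\R)$ and let $u_0(x,t)=\int a(\xi)e(\xi x+\xi^2t)\,d\xi$, which solves $2\pi i\partial_tu_0=\partial_x^2u_0$. If we put a copy of $u_0$ at each integer, with a linear phase, Poisson summation gives
\begin{equation}\label{comb}
\sum_{l\in\Z}e(yl)\,u_0(x-l,t)=\sum_{\xi\in y+\Z}a(\xi)\,e(\xi x+\xi^2t).
\end{equation}
The differences of the frequencies $(\xi,\xi^2)$ on the right belong to the lattice
\begin{equation}\label{lattice}
\{(h,m):\ h\in\Z,\ m-2yh\in\Z\}.
\end{equation}
So the modulus of \eqref{comb} is doubly periodic, and a pattern that $u_0$ displays only once is revived forever. This is the Talbot effect, see \cite{BK}.

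This passage from one profile to a comb is the mechanism by which Banica and Vega \cite{BV} found Riemann's function in the binormal flow. In their work the profile is a self-similar corner, and the shift $y$ is given by the torsion of a polygonal line. Talbot revivals have also produced several counterexamples for the linear equation, see \cite{BBCRV}, \cite{Bo}, \cite{EL}, and the recent articles \cite{CGZ} and \cite{FT}. Our starting point is that \eqref{lattice} uses only that $\Z$ is both a lattice and a ring.

\subsection{Earlier counterexamples, and number fields of large degree}
Cairo \cite{Ca} disproved \eqref{MT}. She showed that a factor $\log R$ is lost for every $C^2$ hypersurface not contained in a hyperplane, which is compatible with \eqref{LMT}. Then Cairo and Zhang \cite{CZ} obtained a loss $R^\beta$, for any $\beta<\frac{n-1}{n-1+k}$, for a family of convex hypersurfaces that is dense in the $C^k$ topology. These hypersurfaces are designed to pass through many points of the projection of a lattice of high rank. The method therefore does not apply to a hypersurface given in advance, and to our knowledge \eqref{LMT} has remained open for the sphere and the paraboloid in every dimension.

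We shall also project lattices of high rank, but ours will be rings. They are provided by the theorem of Golod and Shafarevich \cite{GS}: there is a real quadratic field whose $2$-class field tower is infinite (see also \cite{Ro}). The finite subextensions of this tower are totally real, they all have the same root discriminant $D$, and every power of $2$ occurs as a degree. We embed their rings of integers in $\R^d$ by the $d$ real embeddings. Since the norm of a non-zero algebraic integer is a non-zero integer, we get the following statement, which is all the number theory we need.

\medskip
\noindent\textbf{(GS)} \emph{There is a constant $D\geq1$ such that for each $d\in\{2,4,8,\dots\}$ there is a lattice $\OO\subset\R^d$ of covolume $D^{d/2}$, stable under the coordinatewise product, with}
\begin{equation}\label{norm}
|h_1h_2\cdots h_d|\geq1,\qquad\forall h\in\OO\setminus\{0\}.
\end{equation}

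The idea of letting the degree grow along such a tower, so that a constant gain becomes a power gain, is taken from the recent disproofs of the unit distance conjecture (\cite{OAI}, see also \cite{ABG}) and of the sum-product conjecture over the reals (\cite{BSSZ}).

\subsection{Presentation of the results}
Our result says that any amount of curvature makes \eqref{LMT} false.

\begin{theorem}\label{th}
There is an absolute constant $\varepsilon_0>0$ such that the following holds for all $n\geq2$.

Let $\alpha\in(0,1]$ and let $\Sigma\subset\R^n$ be a compact $C^{2,\alpha}$ hypersurface whose second fundamental form is not identically zero. There is $c>0$ such that for all large $R$ there exist a non-zero $g\in L^2(\Sigma)$ and a weight $w$ supported in $B_R$, with
\begin{equation}\label{normw}
0\leq w\leq1,\qquad\|Xw\|_\infty\leq1,
\end{equation}
and
\begin{equation}\label{loss}
\int_{B_R}|Eg|^2w\geq c\,R^{\alpha\varepsilon_0}\|g\|^2_{L^2(\Sigma)}.
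\end{equation}

Moreover, \eqref{Stein} is false whenever $\lambda\geq0$ and $p\geq1$ satisfy $2\lambda+1-\frac1p<\frac{2\varepsilon_0}{n+3}$.
\end{theorem}

Here are some particular cases of the first part.
\begin{itemize}
\item The sphere, the paraboloid, the hyperbolic paraboloid and the truncated cone all violate \eqref{LMT}. So does the circle in the plane.
\item A connected $C^{2,\alpha}$ hypersurface satisfies \eqref{LMT} if and only if it lies in a hyperplane.
\item For the Schr\"odinger equation, already on the line and for data with frequencies in $[-1,1]$, the estimate
$$\iint_{B_R}|e^{it\Delta}f|^2w\,dxdt\leq C R^\varepsilon\sup_{x,v}\int w(x+vt,t)\,dt\ \|f\|_{L^2}^2$$
is false for $\varepsilon<\varepsilon_0$.
\end{itemize}
For the sphere we shall also see that a power is still lost if the $L^2$ norm of $g$ in \eqref{LMT} is replaced by its $L^\infty$ norm.

Our constant $\varepsilon_0$ is very small and we do not estimate it. The optimal exponent for the sphere, which lies between $\varepsilon_0$ and $\frac{n-1}{n+1}$, remains unknown. The theorem does not contradict the restriction or the Bochner--Riesz conjectures.

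Let us describe the proof. We start from a single profile, a variant of Cairo's example written as a Riesz product, which violates \eqref{MT} for the parabola by a large fixed constant. We take its $d$-th tensor power and form the comb \eqref{comb} with $\OO$ in place of $\Z$. The Talbot effect makes the intensity of this wave periodic on $\R^{2d}$, and Poisson summation gives a non-negative weight with the same periods. Restricting both to the first space and time coordinates, we get a quasi-periodic solution of the one-dimensional equation and a quasi-periodic weight. The constant has been raised to the power $d$, while by \eqref{norm} all the scales involved are only exponential in $d$.

This weight is well distributed along every line $x=x_0+vt$. It is very concentrated on the horizontal lines that correspond to the revival times. A parabolic rescaling makes these lines too short to matter, and it also allows us to replace the parabola by any curved hypersurface.

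In \S\ref{sfirst} we deduce the first part of Theorem \ref{th} from the existence of the quasi-periodic solution and of its weight. These are constructed in \S\ref{scomb}, from a profile that is built in \S\ref{sprofile}. The second part of the theorem is proved in \S\ref{ssecond}, and \S\ref{sbounded} deals with bounded densities on the sphere.

\section{Proof of the first part of Theorem \ref{th}}\label{sfirst}
By a trigonometric polynomial on $\R^2$ we mean a finite linear combination $F$ of functions $e(hx+mt)$ with $h,m$ real. Its mean $\langle F\rangle$ is its constant coefficient, which is also the limit of its averages over large squares. We rely on the following proposition, proved in \S\ref{scomb}.

\begin{prop}\label{propcomb}
There is an absolute constant $L\geq2$ with the following property. Let $d\in\{2,4,8,\dots\}$ and $N=L^d$. There exist a non-empty $\frac1N$-separated set $\Xi\subset[0,L]$ with $\#\Xi\leq N$, and a trigonometric polynomial $W$ with $0\leq W\leq N$, such that the function
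$$u(x,t)=\sum_{\xi\in\Xi}e(\xi x+\xi^2t)$$
satisfies
\begin{equation}\label{gain}
\langle|u|^2W\rangle\geq2^d\,\#\Xi,
\end{equation}
and such that for all $x_*,v\in\R$ and every interval $I$ of length $N$,
\begin{equation}\label{lines}
\int_IW(x_*+vt,t)\,dt\leq3N.
\end{equation}
\end{prop}

In this section the constants $c,C>0$ depend only on $\Sigma$, $n$ and $\alpha$, and $d$ is large in terms of these. The statement to be proved is invariant under isometries acting on $\Sigma$. By choosing an interior point where the second fundamental form is not zero, we may thus suppose that $\Sigma$ contains the graph of a $C^{2,\alpha}$ function $\Psi$, defined near the origin of $\R^{n-1}$, with
$$\Psi(0)=0,\qquad\nabla\Psi(0)=0,\qquad\partial_1^2\Psi(0)=2\kappa>0.$$
For small $s\in\R$ and $\eta\in\R^{n-1}$, Taylor's formula gives
\begin{equation}\label{Taylor}
|\Psi(s\mathbf e_1+\eta)-\kappa s^2|\leq C\big(|s|^{2+\alpha}+|s||\eta|+|\eta|^2\big).
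\end{equation}

The average of $|u|^2W$ over the rectangle $(x_0,t_0)+[-\frac{N^3}2,\frac{N^3}2]\times[-\frac N2,\frac N2]$ is a real trigonometric polynomial in $(x_0,t_0)$, with the same mean as $|u|^2W$. By \eqref{gain} we can fix $(x_0,t_0)$ for which this average is at least $2^{d-1}\#\Xi$. We set
$$\delta=N^{-3/\alpha},\qquad\rho=\delta N^{-3},\qquad H=\frac N{\kappa\delta^2},$$
and we note that $\rho^{-1}\leq\delta^{-2}$, because $\alpha\leq1$. Consider the box
$$\mathcal B=\Big\{z=(z',z_n)\in\R^n:\ |z_i|\leq\frac1{2\rho}\text{ for }i<n,\ \ |z_n|\leq\frac H2\Big\},\qquad|\mathcal B|=\rho^{1-n}H.$$
To $z\in\mathcal B$ we associate
$$x=x_0+\delta z_1,\qquad t=t_0+\kappa\delta^2z_n,$$
so that $(x,t)$ describes the above rectangle. We define $\tilde w(z)=W(x,t)$ on $\mathcal B$, and $\tilde w=0$ elsewhere. Then
\begin{equation}\label{boxgain}
\int_{\mathcal B}|u(x,t)|^2\tilde w(z)\,dz\geq2^{d-1}\#\Xi\,|\mathcal B|.
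\end{equation}

\begin{lemma}\label{lemX}
We have $\|\tilde w\|_{L^\infty}+\|X\tilde w\|_\infty\leq CH$.
\end{lemma}
\begin{proof}
First, $\tilde w\leq N\leq\kappa H$. Let $\ell$ be a line with unit direction $(\omega',\omega_n)$. If $|\omega_n|\geq\frac12$, then along $\ell$ the variable $x$ is an affine function of $t$, and $ds\leq2\,dt/(\kappa\delta^2)$. Inside $\mathcal B$ the variable $t$ stays in an interval of length $N$, so \eqref{lines} gives $\int_\ell\tilde w\,ds\leq6H$.

If $|\omega_n|<\frac12$, then $|\omega'|\geq\frac12$, and $\ell\cap\mathcal B$ has length at most $2\sqrt n/\rho$. Hence
$$\int_\ell\tilde w\,ds\leq2\sqrt n\,N\rho^{-1}\leq2\sqrt n\,N\delta^{-2}=2\sqrt n\,\kappa H.\qedhere$$
\end{proof}

Now we define $g$. Let $Q=[-\frac\rho2,\frac\rho2]^{n-1}$. The cubes $\delta\xi\mathbf e_1+Q$, for $\xi\in\Xi$, are disjoint since $\delta/N>\rho$. On the part of the graph above the cube $\delta\xi\mathbf e_1+Q$ we put
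\begin{equation}\label{defg}
g=\rho^{1-n}\,e(\xi x_0+\xi^2t_0)\,(1+|\nabla\Psi|^2)^{-1/2},
\end{equation}
and we put $g=0$ on the rest of $\Sigma$. Then
\begin{equation}\label{normg}
\|g\|^2_{L^2(\Sigma)}\leq\rho^{1-n}\#\Xi.
\end{equation}

\begin{lemma}\label{lemE}
For $z\in\mathcal B$ we have
$$\Big|Eg(z)-u(x,t)\prod_{i=1}^{n-1}\frac{\sin(\pi\rho z_i)}{\pi\rho z_i}\Big|\leq\frac CN.$$
\end{lemma}
\begin{proof}
By \eqref{defg},
$$Eg(z)=\sum_{\xi\in\Xi}e(\xi x+\xi^2t)\,\rho^{1-n}\int_Qe(z'\cdot\eta)\,e\Big(z_n\big(\Psi(\delta\xi\mathbf e_1+\eta)-\kappa\delta^2\xi^2\big)\Big)d\eta.$$
Since $|\xi|\leq L$ and $\rho\leq\delta$, it follows from \eqref{Taylor} that the last phase is bounded by
$$CH(\delta^{2+\alpha}+\delta\rho)\leq CN(\delta^\alpha+N^{-3})\leq CN^{-2}.$$
Replacing it by zero in each of the at most $N$ terms gives the result.
\end{proof}

On $\mathcal B$ the product in Lemma \ref{lemE} is at least $(2/\pi)^{n-1}$. Using $|a+b|^2\geq\frac12|a|^2-|b|^2$, together with \eqref{boxgain}, $\tilde w\leq N$ and \eqref{normg}, we obtain for large $d$
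$$\int|Eg|^2\tilde w\geq\Big(c\,2^d\#\Xi-\frac CN\Big)|\mathcal B|\geq c\,2^dH\,\|g\|^2_{L^2(\Sigma)}.$$
By Lemma \ref{lemX} the weight $w=\tilde w/(CH)$ satisfies \eqref{normw}, and
\begin{equation}\label{final}
\int|Eg|^2w\geq c\,2^d\|g\|^2_{L^2(\Sigma)}.
\end{equation}
Since $\rho^{-1}+H\leq CN^{1+6/\alpha}$, the box $\mathcal B$ is contained in the ball of radius $R_d=C_1L^{7d/\alpha}$, for a suitable constant $C_1$.

Given a large $R$, we take the largest $d\in\{2,4,8,\dots\}$ with $R_d\leq R$. Then $R<R_{2d}=C_1L^{14d/\alpha}$, so \eqref{final} implies \eqref{loss} with
$$\varepsilon_0=\frac{\log2}{14\log L}.$$

\section{Revivals over a ring of algebraic integers}\label{scomb}
Here we prove Proposition \ref{propcomb}. We need the following profile, whose construction is postponed to \S\ref{sprofile}. We denote $\check\phi(x,t)=\iint\phi(h,m)e(hx+mt)\,dhdm$.

\begin{prop}\label{propprofile}
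For every integer $k\geq1$ there exist a set $J\subset[0,\infty)$, which is a union of $k$ disjoint intervals of length one, and a function $\phi\in C_c^\infty(\R^2)$ with $0\leq\phi\leq1$ and $\check\phi\geq0$, such that
\begin{equation}\label{chords}
\phi(\xi-\xi',\xi^2-\xi'^2)\geq10^{-4},\qquad\forall\xi,\xi'\in J,
\end{equation}
and
\begin{equation}\label{slices}
\sum_{l\in\Z}\ \sup_{h\in[l,l+1)}\phi(h,vh)\leq1,\qquad\forall v\in\R.
\end{equation}
\end{prop}

We fix once and for all an integer $k\geq2\cdot10^4\sqrt D$, with $D$ as in (GS), and the corresponding $J$ and $\phi$. We also fix an integer $b\geq1$ such that $J\subset[0,b]$ and $\phi$ is supported in $[-b,b]^2$, and we set
$$L=(2b+1)^2.$$
None of these objects depends on $d$.

Let $\OO\subset\R^d$ be given by (GS), and let $N=L^d$. Products and squares of vectors of $\R^d$ are taken coordinatewise. By \eqref{norm}, a non-zero element of $\OO$ has no vanishing coordinate, and has at least one coordinate of modulus $\geq1$. In particular,
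\begin{equation}\label{cube}
\text{a cube }\prod_{j=1}^d[l_j,l_j+1)\text{ contains at most one point of any given translate of }\OO.
\end{equation}

\subsection{The solution}
The average of $\#\big((y+\OO)\cap J^d\big)$, for $y$ in a fundamental domain of $\OO$, equals $k^dD^{-d/2}$. So we can choose $y\in\R^d$ such that
\begin{equation}\label{sizeA}
A=(y+\OO)\cap J^d\qquad\text{satisfies}\qquad\#A\geq(2\cdot10^4)^d.
\end{equation}
We define
$$\Xi=\{\xi_1:\ \xi\in A\}\subset[0,L].$$
If $\xi\neq\xi'$ are in $A$, then $\xi-\xi'$ is a non-zero element of $\OO\cap[-b,b]^d$, and \eqref{norm} gives $|\xi_1-\xi_1'|\geq b^{1-d}\geq1/N$. Thus $\Xi$ is $\frac1N$-separated, and by \eqref{cube} we have $\#\Xi=\#A\leq(b+1)^d\leq N$.

The analogue of \eqref{lattice} is the lattice
$$\Gamma=\{(h,m)\in\R^d\times\R^d:\ h\in\OO,\ m-2yh\in\OO\}.$$
If $\xi=y+a$ and $\xi'=y+a'$ with $a,a'\in\OO$, then $\xi^2-\xi'^2=a^2-a'^2+2y(a-a')$. As $\OO$ is a ring, we get the revival property
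\begin{equation}\label{revival}
(\xi-\xi',\xi^2-\xi'^2)\in\Gamma,\qquad\forall\xi,\xi'\in A.
\end{equation}

\subsection{The weight}
We set
$$\Phi(h,m)=\prod_{j=1}^d\phi(h_j,m_j),\qquad W(x,t)=\sum_{(h,m)\in\Gamma}\Phi(h,m)\,e(h_1x+m_1t).$$

\begin{lemma}
The function $W$ is a trigonometric polynomial with $0\leq W\leq N$, and it satisfies \eqref{gain}.
\end{lemma}
\begin{proof}
Only the points of $\Gamma\cap[-b,b]^{2d}$ contribute to the sum. By \eqref{cube} there are at most $(2b+1)^d$ choices for $h$. Once $h$ is fixed, $m$ lies in a translate of $\OO$, so there are at most $(2b+1)^d$ choices for $m$. Since $0\leq\Phi\leq1$, we get $|W|\leq N$.

Let $\Gamma^*$ be the dual lattice. For $Z\in\R^{2d}$, Poisson summation gives
$$\sum_{\gamma\in\Gamma}\Phi(\gamma)e(\gamma\cdot Z)=\frac1{\operatorname{covol}\Gamma}\sum_{\gamma^*\in\Gamma^*}\check\Phi(Z+\gamma^*).$$
The right-hand side is non-negative, because $\check\Phi$ is a tensor power of $\check\phi$. Taking $Z=(x\mathbf e_1,t\mathbf e_1)$ we get $W\geq0$.

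Finally we expand the product $|u|^2W$. All its terms have non-negative coefficients. By \eqref{revival}, each pair $(\xi,\xi')\in A^2$ produces a constant term with coefficient $\Phi(\xi-\xi',\xi^2-\xi'^2)$. So \eqref{chords} and \eqref{sizeA} yield
$$\langle|u|^2W\rangle\geq\sum_{\xi,\xi'\in A}\prod_{j=1}^d\phi(\xi_j-\xi_j',\xi_j^2-\xi_j'^2)\geq10^{-4d}(\#A)^2\geq2^d\,\#\Xi.\qedhere$$
\end{proof}

\subsection{The estimate along lines}
It remains to prove \eqref{lines}. The frequencies of $W$ that do not oscillate along a segment of velocity $v$ and duration $N$ are those in
$$\Gamma_v=\Big\{(h,m)\in\Gamma\cap[-b,b]^{2d}:\ |vh_1+m_1|\leq\frac1N\Big\}.$$
This is an approximate condition on the first coordinates only. The next lemma upgrades it to an exact condition on all the coordinates.

\begin{lemma}\label{lemres}
For every $v\in\R$ there exist $v_1,\dots,v_d\in\R$ such that every $(h,m)\in\Gamma_v$ satisfies $m_j=v_jh_j$ for $1\leq j\leq d$.
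\end{lemma}
\begin{proof}
If $(0,m)\in\Gamma_v$, then $m\in\OO$ and $|m_1\cdots m_d|\leq b^{d-1}/N<1$, so $m=0$ by \eqref{norm}. Hence either $\Gamma_v=\{0\}$, and there is nothing to prove, or $\Gamma_v$ contains a point $(h',m')$ with $h'\neq0$. In the second case no coordinate of $h'$ vanishes, and we set $v_j=m_j'/h_j'$.

Let $(h,m)\in\Gamma_v$. The vector
$$q=hm'-h'm=h(m'-2yh')-h'(m-2yh)$$
belongs to $\OO$, and all its coordinates are bounded by $2b^2$. The first one satisfies
$$|q_1|=|h_1(m_1'+vh_1')-h_1'(m_1+vh_1)|\leq\frac{2b}N.$$
Therefore $|q_1\cdots q_d|\leq(2b^2)^d/N<1$, and \eqref{norm} forces $q=0$. This means that $m_j=v_jh_j$ for all $j$.
\end{proof}

Let $\chi(t)=\big(\frac{\sin\pi t}{2t}\big)^2$. This function is non-negative, it is at least $1$ on $[-\frac12,\frac12]$, and its Fourier transform is $\frac{\pi^2}4(1-|\tau|)_+$. Let $t_I$ be the center of $I$. Since $W\geq0$,
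$$\int_IW(x_*+vt,t)\,dt\leq\int_\R W(x_*+vt,t)\,\chi\Big(\frac{t-t_I}N\Big)dt\leq\frac{\pi^2}4N\sum_{(h,m)\in\Gamma_v}\Phi(h,m).$$
We use successively Lemma \ref{lemres}, \eqref{cube} and \eqref{slices} to get
$$\sum_{(h,m)\in\Gamma_v}\Phi(h,m)\leq\sum_{h\in\OO}\prod_{j=1}^d\phi(h_j,v_jh_j)\leq\prod_{j=1}^d\Big(\sum_{l\in\Z}\ \sup_{s\in[l,l+1)}\phi(s,v_js)\Big)\leq1.$$
As $\pi^2/4<3$, this gives \eqref{lines} and completes the proof of Proposition \ref{propcomb}.

\section{Construction of the profile}\label{sprofile}
We now prove Proposition \ref{propprofile}. As in \cite{Ca}, the frequencies of the weight are signed sums of $k$ points of the curve. Since $k$ is a fixed constant for us, we need no quantitative information on these points.

Let $\theta_1,\dots,\theta_k\in(0,1)$ be algebraically independent over $\mathbb Q$. For $\nu\in\{-1,0,1\}^k$ we denote
$$|\nu|=\sum_i|\nu_i|,\qquad P_\nu=\sum_i\nu_i(\theta_i,\theta_i^2)\in\R^2.$$

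\begin{lemma}\label{lemthree}
If $r>0$ is small enough, then every line through the origin meets the square $P_\nu+[-r,r]^2$ for at most three values of $\nu$.
\end{lemma}
\begin{proof}
For $\nu\neq0$ we have $P_\nu\neq0$. For $\nu,\nu'\neq0$,
$$\det(P_\nu,P_{\nu'})=\sum_{i\neq j}(\nu_i\nu_j'-\nu_i'\nu_j)\,\theta_i\theta_j^2.$$
The monomials on the right are distinct. So the determinant vanishes only if $\nu$ and $\nu'$ are proportional, that is, only if $\nu'=\pm\nu$. There are finitely many points $P_\nu$. Hence for small $r$ a line through the origin can meet only the square with $\nu=0$ and the squares of a single pair $\pm\nu$.
\end{proof}

Let $M\geq1$ be so large that Lemma \ref{lemthree} holds with $r=6/M$, and that the intervals $J_i=[M\theta_i,M\theta_i+1]$ are disjoint. We take $J=\bigcup_iJ_i$, and we denote
$$(h_\nu,m_\nu)=\sum_i\nu_i(M\theta_i,M^2\theta_i^2).$$
Let $\psi$ be a smooth even function with $0\leq\psi\leq1$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Then $\beta=\psi*\psi$ is supported in $[-6,6]$, it satisfies $0\leq\beta\leq6$ and $\check\beta\geq0$, and $\beta\geq1$ on $[-3,3]$. We define
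$$\phi(h,m)=\frac1{1404}\sum_{\nu\in\{-1,0,1\}^k}2^{-|\nu|}\,\beta(h-h_\nu)\,\beta\Big(\frac{m-m_\nu}M\Big)\geq0.$$
Its inverse Fourier transform is a localized Riesz product:
$$\check\phi(x,t)=\frac M{1404}\,\check\beta(x)\check\beta(Mt)\prod_{i=1}^k\Big(1+\cos2\pi(M\theta_ix+M^2\theta_i^2t)\Big)\geq0.$$

We check \eqref{chords}. If $\xi\in J_i$, then $0\leq\xi-M\theta_i\leq1$ and $0\leq\xi^2-M^2\theta_i^2\leq3M$. Thus for $\xi\in J_i$, $\xi'\in J_{i'}$ and $\nu=\mathbf e_i-\mathbf e_{i'}$ we have
$$|\xi-\xi'-h_\nu|\leq1,\qquad|\xi^2-\xi'^2-m_\nu|\leq3M.$$
As $|\nu|\leq2$, this term alone contributes at least $\frac1{4\cdot1404}>10^{-4}$.

We check \eqref{slices}. The linear map $(h,m)\mapsto(h/M,m/M^2)$ sends the support of the term of index $\nu$ into $P_\nu+[-\frac6M,\frac6M]^2$. By Lemma \ref{lemthree}, at most three terms are not identically zero on the line $m=vh$. Each of them is bounded by $\frac{36}{1404}$, and vanishes for $h$ outside an interval of length $12$. Such an interval meets at most $13$ of the intervals $[l,l+1)$. Since $3\cdot13\cdot36=1404$, we obtain \eqref{slices}.

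Lastly, \eqref{slices} implies that $\phi(h,m)\leq1$ for $h\neq0$, and then everywhere by continuity. This proves Proposition \ref{propprofile}, and with it the first part of Theorem \ref{th}.

\section{Proof of the second part of Theorem \ref{th}}\label{ssecond}
We use the classical fact that far from its source a Bochner--Riesz wave looks like an extension from the sphere. Suppose that \eqref{Stein} holds for some $\lambda\geq0$ and $p\geq1$. Here the constants may depend on $n$, $\lambda$ and $p$.

Let $R$ be large, and let $g$ and $w$ be given by the first part of the theorem for $\Sigma=\mathbb S^{n-1}$ and $\alpha=1$, with $\|g\|_{L^2}=1$. Let $T$ be the smallest integer with $T\geq R^{(n+3)/2}$. In polar coordinates we define
$$f(r\theta)=g(\theta)\,e(r)\,r^{\lambda-\frac{n-3}2}\,\mathbf 1_{[T,2T]}(r),\qquad\text{so that}\qquad\|f\|_{L^2}^2\leq CT^{2\lambda+3}.$$

The kernel $K_\lambda$ of $S^\lambda$ is a non-zero multiple of $|z|^{-\frac n2-\lambda}J_{\frac n2+\lambda}(2\pi|z|)$, see \cite[Chapter IV]{SW}. By the asymptotics of the Bessel functions there is $a\in\mathbb C\setminus\{0\}$ such that, for $|z|\geq1$,
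$$K_\lambda(z)=|z|^{-\frac{n+1}2-\lambda}\big(a\,e(-|z|)+\overline a\,e(|z|)+O(|z|^{-1})\big).$$
For $|z|\leq R$ and $T\leq r\leq2T$ we have $|z-r\theta|=r-z\cdot\theta+O(R^2/T)$. It follows that
$$S^\lambda f(z)=\int_T^{2T}\!\!\int_{\mathbb S^{n-1}}g(\theta)\Big(a\,e(z\cdot\theta)+\overline a\,e(2r-z\cdot\theta)+O\Big(\frac{R^2}T\Big)\Big)d\sigma(\theta)\,dr.$$
The second term has zero integral in $r$, because $T$ is an integer. Hence
\begin{equation}\label{far}
S^\lambda f(z)=aT\,Eg(z)+O(R^2),\qquad|z|\leq R.
\end{equation}

A box that meets both $B_R$ and the support of $f$ has a side of length at least $T/(2\sqrt n)$. We integrate first in the direction of this side and use \eqref{normw}. This shows that $\mathcal M(w^p)\leq\mathcal Mw\leq C/T$ on the support of $f$. By Fubini's theorem we also have $\int w\leq CR^{n-1}$. Then \eqref{loss}, \eqref{far} and \eqref{Stein} give
$$cR^{\varepsilon_0}\leq\int|Eg|^2w\leq\frac C{T^2}\Big(\int|S^\lambda f|^2w+R^{n+3}\Big)\leq C\big(T^{2\lambda+1-\frac1p}+1\big).$$
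Letting $R$ tend to infinity we get $\varepsilon_0\leq\frac{n+3}2(2\lambda+1-\frac1p)$, which proves the second part of the theorem.

\section{The case of bounded densities on the sphere}\label{sbounded}
The function \eqref{defg} lives on a very small part of $\Sigma$. The failure of \eqref{LMT} does not depend on this feature.

\begin{prop}
Let $\Sigma=\mathbb S^{n-1}$. For all large $R_*$ there exist a non-zero $g_*\in L^\infty(\Sigma)$ and a weight $w_*$, supported in $B_{R_*}$ and satisfying \eqref{normw}, such that
$$\int|Eg_*|^2w_*\geq R_*^{\frac{\varepsilon_0}{5n}}\|g_*\|_{L^\infty}^2.$$
\end{prop}
\begin{proof}
Let $R=R_*^{1/(4n)}$, and let $g$, $w$, $\rho$ be as in \S\ref{sfirst}, with $\alpha=1$. We have $\rho^{-1}\leq2R$ since $\mathcal B\subset B_R$. After multiplying $g$ by $\rho^{n-1}$ we have $\frac12\leq|g|\leq1$ on its support $F$. Let $q$ be the smallest integer with $q\,\sigma(F)\geq1$, so that $q\leq CR^{n-1}$.

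The set $F$ is a disjoint union of graphs over cubes of side $\rho$. Hence its $\rho$-neighborhood $F^+$ in the sphere has measure at most $C\sigma(F)\leq C/q$. Choose independent uniformly distributed rotations $O_1,\dots,O_q$, and let $\mu(\theta)$ be the number of indices $i$ with $\theta\in O_iF^+$. For each $\theta$, the expectation of $\exp\mu(\theta)$ is at most $(1+C/q)^q\leq C$.

We sum this bound over a $\rho$-net of the sphere with at most $CR^{n-1}$ points. We find rotations for which $\mu\leq C\log R$ on the net. For these rotations, each point of the sphere belongs to at most $C\log R$ of the sets $O_iF$.

Next we set $z^{(i)}=3Rq^2(i,i^2,0,\dots,0)$ for $1\leq i\leq q$. Three distinct points $(i,i^2)$ form a triangle of area at least $1$ and diameter at most $2q^2$, hence of width at least $q^{-2}$. So no line meets three of the balls $z^{(i)}+B_R$. These balls are disjoint, and for large $R$ they are contained in $B_{7Rq^4}\subset B_{R_*}$. Therefore the weight
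$$w_*(z)=\frac12\sum_{i=1}^qw\big(O_i^{-1}(z-z^{(i)})\big)$$
is supported in $B_{R_*}$ and satisfies \eqref{normw}.

Finally we take
$$g_*(\theta)=\sum_{i=1}^q\pm\,e(-z^{(i)}\cdot\theta)\,g(O_i^{-1}\theta),$$
so that $\|g_*\|_{L^\infty}\leq C\log R$ and $Eg_*(z)=\sum_i\pm Eg(O_i^{-1}(z-z^{(i)}))$. By averaging over the signs, there is a choice of them for which
$$\int|Eg_*|^2w_*\geq\frac q2\int|Eg|^2w\geq c\,R^{\varepsilon_0}q\,\sigma(F)\geq c\,R^{\varepsilon_0}.$$
Since $R_*^{\varepsilon_0/(5n)}=R^{4\varepsilon_0/5}$, the result follows for large $R$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABG} N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang and M. M. Wood, Remarks on the disproof of the unit distance conjecture, preprint, 2026.

\bibitem{BV} V. Banica and L. Vega, Riemann's non-differentiable function and the binormal curvature flow, \emph{Arch. Ration. Mech. Anal.} 244 (2022), 501--540.

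\bibitem{BBCRV} J. A. Barcel\'o, J. M. Bennett, A. Carbery, A. Ruiz and M. C. Vilela, Some special solutions of the Schr\"odinger equation, \emph{Indiana Univ. Math. J.} 56 (2007), 1581--1593.

\bibitem{BRV} J. A. Barcel\'o, A. Ruiz and L. Vega, Weighted estimates for the Helmholtz equation and some applications, \emph{J. Funct. Anal.} 150 (1997), 356--382.

\bibitem{BK} M. V. Berry and S. Klein, Integer, fractional and fractal Talbot effects, \emph{J. Mod. Opt.} 43 (1996), 2139--2164.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, The sum-product conjecture is false for real numbers, preprint, 2026.

\bibitem{Bo} J. Bourgain, A note on the Schr\"odinger maximal function, \emph{J. Anal. Math.} 130 (2016), 393--396.

\bibitem{Ca} H. Cairo, A counterexample to the Mizohata--Takeuchi conjecture, arXiv:2502.06137.

\bibitem{CZ} H. Cairo and R. Zhang, Power loss for the Mizohata--Takeuchi conjecture on $C^k$ convex hypersurfaces, arXiv:2512.08064.

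\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, Some sharp inequalities of Mizohata--Takeuchi-type, \emph{Rev. Mat. Iberoam.} 40 (2024), 1387--1418.

\bibitem{CRS} A. Carbery, E. Romera and F. Soria, Radial weights and mixed norm inequalities for the disc multiplier, \emph{J. Funct. Anal.} 109 (1992), 52--75.

\bibitem{CS} A. Carbery and F. Soria, Pointwise Fourier inversion and localisation in $\R^n$, \emph{J. Fourier Anal. Appl.} 3 (1997), 847--858.

\bibitem{CGZ} X. Cen, X. Gao and J. Zhang, A sharp regularity threshold for Schr\"odinger maximal estimates on standard tori, arXiv:2609.29047.

\bibitem{EL} D. Eceizabarrena and R. Luc\`a, Convergence over fractals for the periodic Schr\"odinger equation, arXiv:2005.07581.

\bibitem{GS} E. S. Golod and I. R. Shafarevich, On the class field tower, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 28 (1964), 261--272.

\bibitem{FT} I. Gottlieb Fenves and J. Tan, Sharp lower bounds for the periodic maximal Schr\"odinger operator in higher dimensions, arXiv:2609.32090.

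\bibitem{Mi} S. Mizohata, \emph{On the Cauchy Problem}, Academic Press, 1985.

\bibitem{OAI} OpenAI, Planar point sets with many unit distances, preprint, 2026.

\bibitem{Ro} P. Roquette, On class field towers, in \emph{Algebraic Number Theory} (J. W. S. Cassels and A. Fr\"ohlich, eds.), Academic Press, 1967, 231--249.

\bibitem{St} E. M. Stein, Some problems in harmonic analysis, \emph{Proc. Sympos. Pure Math.} 35, Part 1 (1979), 3--20.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

\bibitem{Ta} J. Takeuchi, On the Cauchy problem for some non-Kowalewskian equations with distinct characteristic roots, \emph{J. Math. Kyoto Univ.} 20 (1980), 105--124.
\end{thebibliography}

\end{document}
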